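\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\pf}{\medskip\noindent{\bf Proof.}\ }
\newcommand{\bx}{\hfill$\blacksquare$\medskip}
\newcommand{\stmt}[2]{\medskip\noindent{\bf #1.} {\it #2}\medskip}
\begin{document}

\begin{center}
{\large\bf ON JACOBI DIAGRAMS WITH A FIXED NUMBER OF LEGS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\small{\bf Abstract.}
We study connected cubic cyclic graphs with $n$ labelled legs, modulo antisymmetry and the IHX relation.
For each $n$ they are generated, over Vogel's algebra $\Lambda$, by graphs that consist of one ladder and
boundedly many further vertices.
Hence, for any fixed number of legs, the dimension grows at most quadratically with the number of loops.
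It also follows that the cubic relation of Vogel's universal Lie algebra makes all modules of diagrams
finitely generated, and that all connection matrices of a weight system have finite rank as soon as the one
for four legs has.

The tools are the infinitesimal braid relations and Kneissler's relations between ladders.}

\section{Introduction}

A {\em diagram with $n$ legs} is a finite graph whose vertices have degree $3$ or $1$.
Each vertex of degree $3$ carries a cyclic order of its edges, and the vertices of degree $1$, the {\em legs},
are labelled $1,\ldots,n$.
The vertexless loop is allowed.
The {\em size} of a diagram is its number of cubic vertices.
Diagrams are always taken modulo antisymmetry and the IHX relation.
Let $F_n$ be the $\Q$-vector space spanned by the connected diagrams with $n$ legs,
and let $F_{n,g}$ be the part spanned by those with first Betti number $g$.

The connected diagrams without legs are the 3-graphs of [5], and the linear functions on $F_0$ are the weight systems.
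Regts, Schrijver, and Sevenster [12] characterized by positivity those that come from real metric Lie algebras.
The present paper concerns the question of how many weight systems there are altogether.
For $n>0$, identifying labels in $F_n$ gives the spaces whose duals are the primitive Vassiliev invariants of
knots and string links [1],[3].

For fixed $n$, the number of diagrams grows factorially with $g$, and so does the general upper bound of Zagier [17].
Much slower growth has long been expected.
Broadhurst [2] conjectured an enumeration for unlabelled legs, and Kneissler [8] showed that a conjecture on
his ladder filtration would give at most quadratic growth.
We prove a quadratic bound for every $n$, also for labelled legs.

Vogel [14] showed that $\Lambda:=F_3$ is a graded commutative algebra, which acts on connected diagrams by insertion at a
cubic vertex; the choice of vertex does not matter.
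Its unit is the diagram $Y$ of size $1$, and the triangle is denoted by $t$.
He also showed that $F_1=0$.
A {\em ladder} consists of two paths, the {\em rails}, joined by $m\geq 1$ consecutive {\em rungs}.
As a diagram with four legs it is denoted by $\Psi^m$.
Attaching the two ends of one rail, and a new leg, to a new vertex gives Vogel's element $x_m\in\Lambda$.

\stmt{Theorem}{For each $n\geq 3$ there is a constant $c_n$ such that the $\Lambda$-module $F_n$ is generated by diagrams
in which all but at most $c_n$ of the cubic vertices lie on one ladder.}

The proof is completed in Section 7.
It passes through the case of at most four legs (Lemma 3), where we find that
\begin{equation}\label{small}
\Lambda=\Q[t,x_3,x_4,\ldots],\qquad F_3=\Q Y+F_4\delta,\qquad F_2=\Q I+F_3\delta .
\end{equation}
Here the first equation means that $t$ and the $x_m$ generate $\Lambda$ (Conjecture 1.1 in [7]).
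The diagram $I$ is a single edge, and $\delta$ attaches two legs, and a new leg, to a new vertex.
We give three consequences.

\stmt{Corollary 1}{For each $n$ we have $\dim F_{n,g}=O(g^2)$ as $g\to\infty$.
The same holds if the legs are unlabelled or coloured.}

\pf
The subalgebra of $\Lambda$ generated by $t$ and the $x_m$ is a graded quotient of
$\Q[t]\oplus\omega\,\Q[t,\sigma,\omega]$, where $t,\sigma,\omega$ have degrees $1,2,3$ ([7],[14]).
By \eqref{small} this subalgebra is $\Lambda$.
Since $\Lambda$ has zero divisors [14], the kernel of the quotient map contains a homogeneous $h\neq0$, and hence
contains $h\omega\,\Q[t,\sigma,\omega]$.
So the part of $\Lambda$ of degree $d$ has dimension $O(d)$.
For $n\geq3$, the theorem gives a bounded number of generators of each size, and the bound follows.
The cases $n\leq2$ follow from \eqref{small}, by cutting an edge if $n=0$.
Forgetting labels gives quotient spaces.
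\bx

Let $s$ denote the crossing of two strands, and let $\asymp$ denote the diagram that joins the two legs at each end
of a pair of strands.
Vogel's universal Lie algebra [15] is governed by the relations
\begin{equation}\label{vogel}
\text{vertexless loop}=d,\qquad \text{edge with a bubble}=\kappa\cdot\text{edge},\qquad p(\Psi)(1+s)=\rho\cdot{\asymp},
\end{equation}
where a bubble is a cycle of length $2$ and $p$ is a monic cubic polynomial.
A quadratic relation of the same kind underlies Deligne's exceptional series ([4], cf.\ [11]).

\stmt{Corollary 2}{Let $R$ be a commutative $\Q$-algebra containing $d,\kappa,\rho$ and the coefficients of $p$.
For each $n$, the $R$-module spanned by all diagrams with $n$ legs, modulo the local relations \eqref{vogel},
is finitely generated.}

\pf
We have $\Psi^3(1-s)=t^2\Psi(1-s)$, and a triangle reduces to a bubble by the IHX relation.
So any diagram that contains a bubble, a triangle, or $\Psi^3$ is a combination of diagrams of smaller size.
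By \eqref{small}, the same is true after inserting any element of $\Lambda$ of positive degree, and for any component of
positive size with at most two legs.
By the theorem, it is true for any sufficiently large component.
Induction on the size leaves finitely many diagrams.
\bx

Extend a weight system $f$ multiplicatively to all diagrams without legs.
Its {\em connection matrix} $C_{f,n}$ has rows and columns indexed by the diagrams with $n$ legs.
The entry at $D,D'$ is the value of $f$ on the graph obtained by glueing equally labelled legs.
Exponential bounds on the ranks of such matrices characterize partition functions [13],[16].

\stmt{Corollary 3}{If $f$ is a weight system and $C_{f,4}$ has finite rank, then $C_{f,n}$ has finite rank for each $n$.}

\pf
The kernels of the $C_{f,n}$ are preserved when further pieces are glued on.
So, modulo these kernels, a piece with four legs may be replaced by a combination of finitely many fixed ones.
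By \eqref{small}, the same holds for pieces with two or three legs.
Apply this to the ladder and to the element of $\Lambda$ in the theorem, in each component.
\bx

The closest earlier work is that of Vogel [14] and Kneissler [6],[7],[8].
They calculate with rungs on three strands, and they derive relations between ladders that are already present in a diagram.
Our task is to show that an arbitrary diagram can be rewritten with boundedly many ladders.
Lemma 1 is the familiar combing of infinitesimal braids, extended to brackets.
The algebra $\overline\AAA_m$ in Lemma 5 is a quotient of the algebra of infinitesimal braids; adding a quadratic relation gives an
algebra of Vogel that is studied by Marin [10].
The main difficulty lies in the diagrams that are alternating in their legs.

We do not know whether the exponent $2$ in Corollary 1 can be lowered to $1$, which for $n=3$ is the true exponent [7].
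Our constants $c_n$ are too large to bound the total number of Vassiliev invariants of given degree.
We also do not decide whether diagrams with an odd number of unlabelled legs vanish (cf.\ [9]).

Sections 2--6 contain six lemmas, from which the theorem follows quickly.

\section{Words}

We write diagrams as tensors built from the bracket and the invariant form of a Lie algebra.
This is only notation: a sum $\sum_z$ over an orthonormal basis stands for an edge.
When the legs are divided into inputs and outputs, we speak of an {\em operator}.
In a product $xy$, the operator $y$ is applied first.
The transpose $x^*$ interchanges inputs and outputs.
Elements of $F_n$ are operators with $n$ inputs and no outputs.
The IHX relation gives the rule for {\em sliding} an edge $u$ over any diagram $T$:
\begin{equation}\label{slide}
\sum_{i=1}^n T(a_1,\ldots,[u,a_i],\ldots,a_n)=0 .
\end{equation}

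Put $\beta(a\otimes b):=[a,b]$, $\delta:=\beta^*$, and $\Psi(a\otimes b):=\sum_z[z,a]\otimes[z,b]$.
Subscripts indicate the strands on which an operator acts.
If $u$ denotes the output of $\beta_{ab}$, then
\begin{gather}
\Psi^*=\Psi,\qquad \Psi s=s\Psi,\qquad \Psi(1-s)=\delta\beta,\label{basic}\\
[\Psi_{ab},\Psi_{ac}+\Psi_{bc}]=0,\qquad \Psi_{uc}\beta_{ab}=\beta_{ab}(\Psi_{ac}+\Psi_{bc}).\label{braid}
\end{gather}
Let $\alpha_X$ be the antisymmetrizing idempotent on a set $X$ of strands, and let $e$ be the one on all inputs.
Call $A\in F_n$ {\em alternating} if $Ae=A$. For such $A$,
\begin{equation}\label{ce}
A\delta e=0\qquad\text{and}\qquad A\beta e=0 .
\end{equation}
For the first equation, apply \eqref{slide} to $A(z,a_1,a_2,\ldots)$ with $u=z$, and sum over $z$.
For the second, let $u$ be a further input.
In both cases the nonzero terms of \eqref{slide} become equal after antisymmetrization.

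A {\em letter} is a rung $\Psi_{ab}$ or a bracket $\beta_{ab}$.
A {\em word} is a product of letters and permutations, and its {\em length} is the number of letters.
It {\em begins} with the letter that is applied first.
It {\em touches} an input if the strand of that input meets a letter.
Let $\AAA_m$ be the algebra spanned by the words on $m$ strands without brackets.
By \eqref{basic}, $\delta\beta\in\AAA_m$.

\stmt{Lemma 1}{A word that touches an input $c$ is a linear combination of words of the same length that begin with a
letter involving $c$. These words touch the same inputs.}

\pf
Let $y$ be the first letter involving $c$, and suppose that a letter $x$ comes just before it.
If $x$ and $y$ have no strand in common, they commute.
Otherwise we rewrite $yx$ as a combination of products of two letters, the first of which involves $c$.
For two rungs use the first equation of \eqref{braid}.
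For a rung and a bracket, in either order, use the second.
For two brackets use the Jacobi identity.
These steps do not change which legs lie in the same component.
Repeat until a letter involving $c$ comes first.
\bx

For a sequence $J$ of outputs $y_i$, let $Y_J$ be the product of the operators $\operatorname{ad}y_i$.
The diagram $\langle Y_Ja,c\rangle$ is a path from the input $a$ to the input $c$, carrying the outputs $J$.
Up to sign and the order of the outputs, it is $\beta_{ac}$ if $|J|=1$ and $\Psi_{ac}$ if $|J|=2$.
For $|J|=3$ we call it $E_{ac}$.
If $u$ is an output of $\delta_c$, then, again up to sign and order,
\begin{equation}\label{paths}
\beta_{au}\delta_c=\Psi_{ac}\qquad\text{and}\qquad\Psi_{au}\delta_c=E_{ac}.
\end{equation}
Since $[\operatorname{ad}y,\operatorname{ad}y']=\operatorname{ad}[y,y']$, and since reversing the path gives a sign $(-1)^3$,
\begin{equation}\label{E}
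\parbox{0.85\textwidth}{permuting the outputs of $E_{ac}$ changes it by a combination of operators $\sigma\delta\Psi_{ac}$,
with $\sigma$ a permutation; and $E_{ac}(1+s_{ac})$ is such a combination.}
\end{equation}

\section{A symmetrization lemma}

For $n\geq3$ and an input $c$, let $N_n^c\subseteq F_n$ be spanned by the diagrams $Ux$, where $U$ is {\em connected} and $x$
is a letter involving $c$.
Put $N_n:=\sum_cN_n^c$.
This space is invariant under permutations, rungs, and $\Lambda$.

Let $T\in F_n$ be a diagram of positive size, and delete the leg $c$ together with its neighbour.
If what remains is connected, then $T=\pm T'\delta_c$ with $T'\in F_{n+1}$.
If not, slide $c$ over one of the two components.
This gives a sum of diagrams $U\beta_{ca}$ with $U$ connected, and the sum is empty if that component has no further legs.
Hence
\begin{equation}\label{peel}
F_n=N_n^c+F_{n+1}\delta_c\quad(n\geq3),\qquad F_2=\Q I+F_3\delta .
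\end{equation}

A {\em tripod} is an operator $\tau(J,K,L):=\langle[Y_Ja,Y_Kb],Y_Lc\rangle$ with inputs $a,b,c$.
Let $U$ be a connected diagram to which all outputs of a tripod $\tau$ are attached; $U$ may have further legs.
Then:
\begin{equation}\label{tripod}
\parbox{0.85\textwidth}{if $\tau$ has three outputs, then $U\tau\in N_n^c$; if $\tau$ has four outputs, then
$U\tau(1+s_{ab})\in N_n$.}
\end{equation}
Indeed, if two arms together carry at most one output, then $\tau$ begins with a letter on the inputs of these arms,
and the rest of $U\tau$ is connected.
By sliding we may assume $L=\emptyset$.
With three outputs, $J$ or $K$ then has at most one element, which proves the first statement.

With four outputs, work modulo $N_n$.
By the first statement, the order of the outputs on an arm is irrelevant.
So only the elements $\phi(J):=U\tau(J,K,\emptyset)$ remain, where $J,K$ are complementary pairs in $\{1,2,3,4\}$.
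The tripod with output $i$ on arm $a$ and the three others on arm $c$ gives $0$.
Sliding those three off arm $c$ yields $\sum_{j\neq i}\phi(\{i,j\})=0$ for each $i$.
Adding these equations for $i\in J$ and subtracting them for $i\in K$ gives $\phi(J)=\phi(K)$.
As $\phi(J)s_{ab}=-\phi(K)$, we have \eqref{tripod}.

\stmt{Lemma 2}{Let $n\geq3$ and let $a,c$ be distinct inputs. Then
\[
\text{\rm(i) } N_n=N_n^c,\qquad \text{\rm(ii) } F_n(1+s_{ac})\subseteq N_n,\qquad
\text{\rm(iii) } F_n=N_n+F_{n+1}E_{ac}.
\]}

\pf
We use induction on the size, for all $n$ together.
In each size we prove (i), (ii), (iii) in this order.

(i) Consider $Ux$, with $U$ connected and $x$ a letter on inputs $a,b\neq c$.
First let $x=\beta_{ab}$, with output $u$.
If $n=3$, sliding gives $U([a,b],c)=-U(b,[a,c])$, which is in $N_3^c$.
If $n\geq4$, then $U\in N^c_{n-1}+F_nE_{uc}$ by induction.
For the first summand apply Lemma 1.
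For the second apply \eqref{tripod}, since $E_{uc}\beta_{ab}$ is a tripod with three outputs.

Next let $x=\Psi_{ab}$.
By \eqref{basic}, $2Ux=U(1+s_{ab})\Psi_{ab}+(U\delta)\beta_{ab}$.
The last term has just been treated.
By induction $U(1+s_{ab})\in N_n^c$, so Lemma 1 applies to the first term.

(ii) Let $a,b,c$ be distinct inputs. We show $T(1+s_{ab})\in N_n$ for $T\in F_n$.
A letter that involves $a$ either commutes with $\delta_c$ or meets one of its outputs.
So \eqref{paths} gives
\begin{equation}\label{push}
N^a_{n+1}\delta_c\subseteq N_n+F_{n+1}E_{ac}.
\end{equation}
By \eqref{peel} we may assume $T=T'\delta_c$.
By induction $T'(1+s_{ab})\in N_{n+1}^a$.
So $T(1+s_{ab})\equiv UE_{ac}$ modulo $N_n$, for some $U\in F_{n+1}$.

By \eqref{E} we may assume that $U$ is symmetric in two outputs of $E_{ac}$.
Then $U\in N^b_{n+1}$ by induction.
A letter that involves $b$ either commutes with $E_{ac}$, or forms with it a tripod with three or four outputs.
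Hence $UE_{ac}(1+s_{ab})\in N_n$ by \eqref{tripod}.
Since $(1+s_{ab})^2=2(1+s_{ab})$, we get $T(1+s_{ab})\in N_n$.

(iii) Again let $T=T'\delta_c$, and put $A:=T'e$.
By (i) and (ii), $T'-A\in N_{n+1}^a$, so \eqref{push} applies to $(T'-A)\delta_c$.
By \eqref{ce} and (ii), $A\delta_c\in N_n$.
\bx

A {\em block} on $j$ strands is an operator $w\delta_i$, where $w$ is a word on $j+1$ strands with exactly one bracket.
By \eqref{braid}, this bracket can be moved to the end.
So, up to permutations on both sides, the blocks span $\beta\AAA_{j+1}\delta$.
For $n\geq3$ we have:
\begin{gather}
T-Te\in N_n\quad\text{for all }T\in F_n,\label{alt}\\
N_n=F_{n-1}\beta\AAA_n,\label{N}\\
F_n\text{ is spanned by $N_n$ and the elements $Up$, with $U\in N_n$ and $p$ a block.}\label{F}
\end{gather}
Here \eqref{alt} restates Lemma 2(ii).
Equation \eqref{N} follows by induction on the size, because $T\Psi=(T-Te)\Psi+\frac12Te\,\delta\beta$.

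For \eqref{F}, the proof of (iii) shows that $F_n=N_n+N_{n+1}\delta_c$ for any $c$.
By \eqref{N}, this is $N_n+F_n\beta\AAA_{n+1}\delta_c$.
Apply the same to the first factor, choosing for $c$ the output of $\beta$, and repeat.
Since $\delta\beta\in\AAA_{n+1}$, the successive blocks merge into one.

\section{Diagrams with three or four legs}

\stmt{Lemma 3}{The $\Lambda$-module $F_4$ is generated by the ladders $\Psi^m$, with the legs labelled in any way.
Moreover, \eqref{small} holds.}

\pf
Let $L$ be the $\Lambda$-submodule generated by the ladders.
It contains $F_3\beta$, as $Y\beta$ is a ladder with one rung.
A rung added to $Y\beta$ gives $\pm tY\beta$ or a ladder with two rungs.
So $F_3\beta\Psi_{ij}\subseteq L$.

We first show $N_4\subseteq L$.
By \eqref{N}, it suffices that $T\Psi_{ij}\in L$ for any ladder $T$.
Let $T$ have legs $1,2$ at one end and $3,4$ at the other.
By \eqref{basic}, $T$ is fixed by the Klein four-group, and $T\Psi_{34}$ is a ladder.
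So only $T\Psi_{13}$ and $T\Psi_{23}$ remain.

Put $u:=T\Psi_{13}$ and work modulo $L$.
Then $us_{13}\equiv u$, as $u(1-s_{13})\in F_3\beta$.
Also $us_{12}\equiv T\Psi_{23}$, as $T(1-s_{12})\in F_3\beta$.
By sliding, $T(\Psi_{13}+\Psi_{23}+\Psi_{34})$ equals, up to sign, $T$ with a bubble on leg $3$, which is in $L$.
Hence $us_{12}\equiv-u$.
As $s_{12}s_{13}$ has order $3$, we get $u\equiv0$, and so also $T\Psi_{23}\equiv0$.

By \eqref{alt} it remains to show $F_4e=0$.
Since $\Psi e=\frac12\delta\beta e$, and all elements of $F_3=\Lambda$ are alternating [14], we get from \eqref{N} and \eqref{ce} that
$N_4e\subseteq F_3\beta e=0$.
Elements of $N_4$ are fixed by the Klein four-group. Therefore
\begin{equation}\label{three}
N_4\alpha_X=0\quad\text{whenever }|X|=3 .
\end{equation}
By \eqref{F} it suffices to prove $N_4pe=0$ for each block $p$.
We use induction on the size of $p$, and we may assume that the bracket of $p$ comes last.
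Let $c$ be its output.
Call an output of $p$ {\em straight} if an edge joins it directly to an input.

Let $a\neq c$ be an output that is not straight.
Then $p^*=w\delta_c$ for a word $w$ touching $a$.
By Lemma 1, \eqref{paths}, \eqref{E}, and $\delta\beta=\Psi(1-s)$, the operator $p^*(1+s_{ac})$ is a combination of operators
$p'\Psi_{ij}$.
Here $p'$ is a smaller block or a permutation; note that by \eqref{paths} a rung is itself a block.
Transposing, and using induction, we get $N_4(1+s_{ac})pe=0$.
So, by \eqref{three},
\begin{equation}\label{two}
N_4pe=0\quad\text{if at least two outputs other than $c$ are not straight.}
\end{equation}

In the remaining case, $p$ has two straight outputs.
Up to permutations, $p$ is then the identity on two strands $a_3,a_4$, and it is $\beta q$ on the other two,
with $q=w\delta$ and $w$ a word in $\AAA_3$.
If $q$ is disconnected, then $p$ is $\pm t^m$ times a bubble or a rung, and $N_4p\subseteq N_4$.

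So let $q$ be connected, with outputs $u,v,v'$, and let $U\in N_4$.
Because of the factor $e$, we may assume that $U$ is antisymmetric in its last two legs.
By the Klein symmetry it is then antisymmetric in its first two legs.
Let $\gamma(u,v,v')$ be $U([u,v],v',a_3,a_4)$, composed with $q$ and $e$.
Slide $u$ over $U$.
The terms containing $[u,a_3]$ or $[u,a_4]$ vanish by \eqref{two}.
What is left is $\gamma(u,v,v')=\gamma(u,v',v)$, and this holds for every ordering of the outputs of $q$.
As $\gamma$ is antisymmetric in its first two arguments, $\gamma=0$.
Thus $F_4=L$.

We turn to \eqref{small}. The statement on $F_2$ is in \eqref{peel}.
It gives $F_2\beta\subseteq\Q Y+F_3\Psi$.
Since $F_3\Psi\subseteq F_4\delta$ by \eqref{paths}, we get $F_3=\Q Y+F_4\delta$ from \eqref{peel}.
Finally, composing a ladder of $m$ rungs with $\delta$ gives a combination of $t^m$ and $x_m$, where $x_1,x_2\in\Q[t]$.
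So $t$ and the $x_m$ generate $\Lambda$, by induction on the degree.
\bx

\section{Words with a marked strand}

\stmt{Lemma 4}{Let $a,b,c$ be distinct inputs of a word $w$ that touches $a$ and $b$.
Then $w(1+s_{ab})$ is a linear combination of operators $w'x$, where $w'$ is a shorter word and $x$ is one of
\[
\Psi_{uv},\qquad \beta_{uv},\qquad \beta_{cu},\qquad \delta\beta_{cu}\qquad(u,v\neq c).
\]}

\pf
Call such combinations {\em negligible}.
They remain negligible after multiplication on the right by permutations that fix $c$.

Consider a tree with inputs $a,b,c$ and two outputs.
Slide $c$ onto the four outer edges of the rest of the tree, and write that rest in terms of $\Psi_{ab}$ and $s\Psi_{ab}$.
This expresses the tree in operators $\beta\Psi_{ab}$ and $\Psi\beta_{cu}$, up to permutations of the outputs.
So the tree is negligible.
It stays negligible when followed by $\delta$, since $\delta\Psi\in\AAA_3\delta$ by transposing \eqref{braid}.
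Hence, in a product of two rungs that connects $a,b,c$, we may use $s\Psi\equiv\Psi$ for either rung.

Apply Lemma 1 to $a$, and then to $b$.
Modulo negligible terms, $w$ becomes a combination of words $w''y\Psi_{ac}$, where $y$ is a letter that involves $b$ and an
output of $\Psi_{ac}$.
If $y$ is a bracket, the word is negligible.
If $y$ is a rung, we may assume $y=\Psi_{bc}$.
So put $X:=\Psi_{bc}\Psi_{ac}$ and $X':=\Psi_{ac}\Psi_{bc}$.
Since $Xs_{ab}=s_{ab}X'$, we must show $X+s_{ab}X'\equiv0$.

By \eqref{braid}, $X\equiv X'+\Psi_{ab}\Psi_{bc}\equiv(1+s_{bc})X'$.
In the same way $X'\equiv(1+s_{ac})X$.
Since $s_{bc}X\equiv X$, the element $X$ has three translates under permutations of its outputs; let $S$ be their sum.
Then
\[
X\equiv(1+s_{bc})(1+s_{ac})X\equiv X+S,
\qquad
X+s_{ab}X'\equiv X+s_{ab}(1+s_{ac})X\equiv S .
\]
The first congruence gives $S\equiv0$, and the second completes the proof.
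\bx

For a strand $c$ of a word, write $\varepsilon_c$ for the antisymmetrizer on all its other input strands.
If $w$ touches all inputs other than $c$, Lemma 4 shows that $w-w\varepsilon_c$ is negligible.

Suppose there are at least three strands, and let $c\neq c'$.
The permutations that fix $c$ or $c'$ generate the symmetric group.
Hence, if $\varepsilon$ is the antisymmetrizer on all strands, there are $y,y'$ in the group algebra with
\begin{equation}\label{switch}
1=\varepsilon+y(1-\varepsilon_c)+y'(1-\varepsilon_{c'}).
\end{equation}
Let $\BB_m\subseteq\AAA_m$ be spanned by the products of permutations and at most $2^{m-2}$ ladders $\Psi_{ij}^k$.

\stmt{Lemma 5}{For $m\geq2$ we have $\AAA_m=\BB_m+\AAA_m\,\delta\beta\,\BB_m=\BB_m+\BB_m\,\delta\beta\,\AAA_m$.}

\pf
Let $\overline\AAA_m$ be $\AAA_m$ modulo the ideal generated by $\delta\beta$.
It suffices to show that $\BB_m$ maps onto $\overline\AAA_m$.
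The first equation then follows by induction on the length, and the second by transposition.

The case $m=2$ is clear.
For $m\geq3$, let $\mathcal J\subseteq\overline\AAA_m$ be spanned by the products of two words, each of which leaves some
input untouched.
By induction on $m$, it suffices to show $\mathcal J=\overline\AAA_m$.

Fix $c$, and let $x$ be a combination of words on the strands other than $c$, with $\varepsilon_cx=0$.
We claim that $wx\in\mathcal J$ for each word $w$.
This is clear if $w$ leaves an input untouched.
Otherwise, by Lemma 4, $wx$ is a combination of terms $w'(\Psi_{uv}x)$ with $u,v\neq c$ and $w'$ shorter.
Since $\varepsilon_c\Psi_{uv}=0$ in $\overline\AAA_m$, the claim follows by induction on the length of $w$.

In particular, $\overline\AAA_m(1-\varepsilon_c)\subseteq\mathcal J$ for each $c$.
Moreover, $w\varepsilon=0$ for each word $w$ of positive length.
Now apply \eqref{switch}.
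\bx

\section{Alternating diagrams}

Consider the diagrams whose cubic vertices can be partitioned into at most $\ell$ ladders and single vertices, and insert
elements of $\Lambda$ at any of their vertices.
Linear combinations of the resulting diagrams are called {\em $\ell$-simple}.
A product of an $\ell$-simple and an $\ell'$-simple operator is $(\ell+\ell')$-simple.

\stmt{Lemma 6}{For each $n\geq3$ there is an $\ell$ such that every alternating element of $F_n$ is a sum of elements $Ug$,
with $U\in N_n$ and $g$ an $\ell$-simple operator.}

\pf
For $j\leq n$, let $\PP_j$ be the algebra generated by the blocks and permutations on the first $j$ of $n$ strands.
It is graded by size, and it contains $\AAA_j$ by \eqref{paths}.
Let $R_r$ be spanned by the elements $Upe$ with $U\in N_n$ and $p\in\PP_n$ of size less than $r$.
Write $\equiv$ for congruence modulo $R_r$.
By \eqref{alt},
\begin{equation}\label{insert}
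Tpe\equiv Tepe\quad\text{for $T\in F_n$ and $p\in\PP_n$ of size less than $r$.}
\end{equation}
We prove the following by induction on $j=2,\ldots,n$.
\begin{equation}\label{claim}
\parbox{0.85\textwidth}{There is an $\ell_j$ such that, for all $T\in F_n$ and all $p\in\PP_j$ of any size $r$, we have
$Tpe\equiv Tge$ for some $\ell_j$-simple $g\in\PP_n$.}
\end{equation}
The lemma follows from the case $j=n$, using \eqref{F} and induction on $r$.

For $j=2$, the operator $p$ has four legs apart from its straight strands.
So $p$ itself is $4$-simple, by Lemma 3.

Let $j\geq3$.
Call a term $T\sigma p_3bp_1e$ {\em good} if $\sigma$ is a permutation, $p_1,p_3\in\PP_{j-1}$, the operator $b\in\PP_n$ is
$(2^{j-1}+2)$-simple, and the sizes of $p_1,b,p_3$ add up to $r$.
We will show:
\begin{equation}\label{good}
\text{$Tpe$ is congruent to a linear combination of good terms.}
\end{equation}
This implies \eqref{claim}.
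Indeed, if $p_3$ has positive size, insert $e$ between $p_3$ and $b$ by \eqref{insert}, and apply \eqref{claim} for $j-1$ to
$T\sigma p_3e$.
The error, multiplied by $bp_1e$, lies in $R_r$.
Then apply \eqref{claim} for $j-1$ to $p_1$.

We prove \eqref{good} by induction on $r$, the case $r=0$ being clear.
Call a term $Tp_2p_1e$ {\em split} if $p_2\in\PP_j$, $p_1\in\PP_{j-1}$, the size of $p_1$ is positive, and the two sizes add up to $r$.
Split terms satisfy \eqref{good}.
This is clear if $p_2$ has size $0$.
Otherwise insert $e$ between $p_2$ and $p_1$, apply the induction hypothesis to $Tp_2e$, and remove the inserted $e$ again by
\eqref{insert}.

Now let $p$ be a product of blocks and permutations.
By \eqref{insert}, a permutation between two blocks can be changed at the cost of a sign.
So we may arrange that each $\delta$ other than the first acts on the output of the preceding bracket.
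As $\delta\beta\in\AAA_{j+1}$, the blocks then merge.
Hence we may assume $p=w\delta_1$, where $w$ is a word on $j+1$ strands with one bracket.
Two inputs of $w$ come from $\delta_1$.
The other $j-1\geq2$ we call {\em old}.
Apply \eqref{switch} to the inputs of $w$, with $c$ and $c'$ old.

First consider the term $Tw\varepsilon\delta_1e$.
Since $\Psi\varepsilon=\frac12\delta\beta\varepsilon$, it is a combination of terms $Tp_2(\beta\sigma\delta_1)e$, with
$p_2\in\PP_j$ and $\sigma$ a permutation.
If $\beta$ joins two old strands, it commutes with $\delta_1$, and the term lies in $N_ne\subseteq R_r$.
Otherwise $\beta\sigma\delta_1$ lies in $\PP_2$ up to permutations, and the term is split.

For the other two terms of \eqref{switch} we may permute the old strands, because of the factor $e$.
So let $c$ be the last old strand.
It suffices to prove \eqref{good} for all terms
\[
Twx\delta_1e
\]
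such that $wx\delta_1$ has size $r$, $w$ is a word on $j+1$ strands with one bracket, and $x\in\AAA_j$ acts on the strands other than $c$ and
satisfies $\varepsilon_cx=0$.
We use induction on the length of $w$.
By Lemma 5,
\begin{equation}\label{x}
x\delta_1\in\BB_j\,\delta\,\PP_{j-1}.
\end{equation}

Suppose that $w$ leaves an input untouched.
Up to permutations, $w$ then lies in $\beta\AAA_j$, which by Lemma 5 is contained in $\PP_{j-1}\,\beta\,\BB_j$.
Together with \eqref{x}, this writes our term as a combination of good terms.

Suppose that $w$ touches all its inputs.
By Lemma 4 and $\varepsilon_cx=0$, we may replace $w$ by $w'y$, where $w'$ is shorter and $y$ is one of the four operators in that lemma.

If $y=\beta_{uv}$ with $u,v\neq c$, then $yx\delta_1\in\PP_{j-1}$, and the term is split.

If $y=\Psi_{uv}$, write $y=\frac12(1+s_{uv})\Psi_{uv}+\frac12\delta\beta_{uv}$.
The second summand gives a split term.
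The first is absorbed into $x$, which preserves $\varepsilon_cx=0$ and shortens $w$.

If $y$ is $\beta_{cu}$ or $\delta\beta_{cu}$, the term has the form $Tp_2\beta_{cu}x\delta_1e$ with $p_2\in\PP_j$.
If $p_2$ has size $0$, it is a combination of good terms by \eqref{x}.
Otherwise, by \eqref{insert}, it is congruent to $A\beta_{cu}x\delta_1e$, where $A:=Tp_2e$ is alternating.
Let $\beta^{(i)}$ denote the operator that replaces a strand $i$ by $[u,i]$.
Sliding $u$ over $A$ gives
\[
\sum_iA\,\beta^{(i)}x\delta_1e=0,
\]
where $i$ runs through all $n$ strands other than $u$.
Of these, $n-j+1$ pass straight through $x\delta_1$, namely $c$ and the last $n-j$ strands.
Their terms are equal, since interchanging two of them gives one sign from $A$ and one from $e$.
For each of the other $j-1$ strands $i$ we have $\beta^{(i)}x\delta_1\in\PP_{j-1}$, so by \eqref{insert} its term is congruent
to a split term.
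Solving for the term with $i=c$ finishes the proof of \eqref{good}.
\bx

\section{Proof of the Theorem}

We first show by induction that for each $n\geq3$ there is an $\ell(n)$ such that all elements of $F_n$ are $\ell(n)$-simple.
For $n=3$ we can take $\ell(3)=1$, as $F_3=\Lambda Y$.
Let $n\geq4$.
Since $F_{n-1}\beta\AAA_n\delta\subseteq F_{n-1}$, equation \eqref{N} and Lemma 5 give
\[
N_n=F_{n-1}\,\beta\,\BB_n .
\]
So the elements of $N_n$ are $(\ell(n-1)+1+2^{n-2})$-simple.
By \eqref{alt}, each element of $F_n$ is the sum of an element of $N_n$ and an alternating element.
Hence Lemma 6 supplies $\ell(n)$.

In a connected diagram, all inserted elements of $\Lambda$ can be moved to one vertex.
So the $\Lambda$-module $F_n$ is generated by diagrams that consist of at most $\ell(n)$ ladders and single vertices.

Let $\Lambda_+$ be the ideal of elements of positive degree.
We use Kneissler's square-tunnelling relation ([6], Theorem 2 and its corollary).
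Let $D_{a,b}\in F_n$ be a diagram containing two disjoint ladders with $a$ and $b$ rungs, the rest of the diagram being fixed.
Then
\[
D_{a,b}-D_{a+2,\,b-2}\in\Lambda_+F_n\qquad\text{if $a\geq2$, $b\geq4$, and $a+b\geq7$.}
\]
In each of our generators, transfer rungs in this way to a longest ladder, until every other ladder has at most three rungs.
It follows that $F_n/\Lambda_+F_n$ is spanned by diagrams in which all but at most $c_n:=6\,\ell(n)$ cubic vertices lie on one
ladder.
By induction on the size, these diagrams generate $F_n$ as a $\Lambda$-module.
\bx

\section*{References}
{\small
\begin{itemize}
\item[{[1]}] D. Bar-Natan, On the Vassiliev knot invariants, {\em Topology} 34 (1995) 423--472.

\item[{[2]}] D.J. Broadhurst, Conjectured enumeration of Vassiliev invariants, arXiv:q-alg/9709031.

\item[{[3]}] S. Chmutov, S. Duzhin, J. Mostovoy, {\em Introduction to Vassiliev Knot Invariants},
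Cambridge University Press, Cambridge, 2012.

\item[{[4]}] P. Deligne, La s\'erie exceptionnelle de groupes de Lie,
{\em Comptes Rendus de l'Acad\'emie des Sciences Paris, S\'erie I} 322 (1996) 321--326.

\item[{[5]}] S.V. Duzhin, A.I. Kaishev, S.V. Chmutov, The algebra of 3-graphs,
{\em Proceedings of the Steklov Institute of Mathematics} 221 (1998) 157--186.

\item[{[6]}] J.A. Kneissler, On spaces of connected graphs I: Properties of ladders, in: {\em Knots in Hellas '98},
Series on Knots and Everything 24, World Scientific, 2000, pp.~252--273; arXiv:math/0301018.

\item[{[7]}] J.A. Kneissler, On spaces of connected graphs II: Relations in the algebra $\Lambda$,
{\em Journal of Knot Theory and its Ramifications} 10 (2001) 667--674; arXiv:math/0301019.

\item[{[8]}] J.A. Kneissler, On spaces of connected graphs III: The ladder filtration,
{\em Journal of Knot Theory and its Ramifications} 10 (2001) 675--686; arXiv:math/0301020.

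\item[{[9]}] G. Kuperberg, Odd Vassiliev invariants vanish at four loops, arXiv:2608.11334.

\item[{[10]}] I. Marin, A maximal cubic quotient of the braid algebra, arXiv:1811.04964.

\item[{[11]}] K. Morrison, N. Snyder, D.P. Thurston, Towards the quantum exceptional series, arXiv:2402.03637.

\item[{[12]}] G. Regts, A. Schrijver, B. Sevenster, On partition functions for 3-graphs, arXiv:1503.00337.

\item[{[13]}] A. Schrijver, On Lie algebra weight systems for 3-graphs,
{\em Journal of Pure and Applied Algebra} 219 (2015) 4597--4606.

\item[{[14]}] P. Vogel, Algebraic structures on modules of diagrams,
{\em Journal of Pure and Applied Algebra} 215 (2011) 1292--1339.

\item[{[15]}] P. Vogel, The universal Lie algebra, preprint, Universit\'e Paris VII, 1999.

\item[{[16]}] W. Whistler, Mixed partition functions are exactly the graph parameters of exponentially bounded
edge-connection rank, arXiv:2607.27198.

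\item[{[17]}] D. Zagier, Vassiliev invariants and a strange identity related to the Dedekind eta-function,
{\em Topology} 40 (2001) 945--960.
\end{itemize}
}

\end{document}
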